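\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}

\begin{document}

\title[The $(2,3,7)$-generation of groups of Lie type]{The $(2,3,7)$-generation of the simple groups\\ of Lie type over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finitely many groups, which finite simple exceptional groups of Lie type are Hurwitz groups. In particular, $E_7(q)$ and $E_8(q)$ are Hurwitz for all sufficiently large $q$, in every characteristic. For $q$ large and prime to $42$, we also settle the question for the symplectic and orthogonal groups of each dimension, and for the linear and unitary groups of each dimension $n\geq 32$.
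\end{abstract}

\maketitle

\section{Introduction}

Once a group is known to be generated by an involution and an element of order $3$, one may ask how small the order of their product can be. In a non-abelian simple group other than $\mathrm{Alt}(5)$ this order is at least $7$. The non-trivial finite quotients of
$$\Delta=\langle x,y,z\mid x^2=y^3=z^7=xyz=1\rangle$$
are called \emph{Hurwitz groups}. They are the groups of $84(g-1)$ automorphisms of compact Riemann surfaces of genus $g\geq2$.

The $(2,3)$-generated simple groups of Lie type were determined, up to finitely many, by Liebeck and Shalev \cite{LSh} and by L\"ubeck and Malle \cite{LM}. Explicit constructions, such as those of Pellegrini \cite{Pe} in dimensions $6$ and $7$, then address the remaining groups. For Hurwitz groups even the asymptotic problem has remained open, see the survey \cite{Co}. The answer is known for the alternating and sporadic groups and for the classical groups of dimension at most $7$ (see \cite{PT}). For instance, for odd $q\geq 5$ the group $\PSp_6(q)$ is Hurwitz \cite{TV}, whereas $\Omega_7(q)$ never is (see \cite{PT,Pe}). Many classical groups of dimension a few hundred or more are Hurwitz \cite{LTW,LT}, and many of small dimension are not \cite{DTZ,VZ}.

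Among the exceptional groups, ${}^2B_2(q)$ has order prime to $3$. Malle \cite{Ma1,Ma2} settled four further families (see also \cite{Jo}). The Hurwitz groups among them are $G_2(q)$ for $q\geq5$, ${}^2G_2(q)$ for $q\geq27$, ${}^3D_4(q)$ for $q\neq4$ prime to $3$, and ${}^2F_4(2^f)$ for $3\mid f$. For the types $F_4$, $E_6$, $E_7$ and $E_8$ much less is known. Larsen, Lubotzky and Marion \cite{LLM1,LLM2}, answering a question of Guralnick, showed that $F_4(q)$, $E_7(q)$ and $E_8(q)$ are Hurwitz when $q$ is a power of $p^e$, where $p$ is a large prime and $e$ is an unspecified constant. They could take $e=1$ for a set of primes of positive density. They obtained the same conclusion for most classical types, but left $E_6$ open. Pierro \cite{Pi} found Hurwitz generators for $F_4(3)$, $F_4(5)$, $F_4(7)$, $F_4(8)$, $E_6(3)$ and $E_7(2)$. He also proved that ${}^2E_6(7^f)$ is never Hurwitz, and that $F_4(2^f)$ and $E_6(7^f)$ are not Hurwitz when $3\nmid f$.

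Together with Malle's results, Theorems \ref{F4}, \ref{E6} and \ref{E78} give our main result.

\begin{theoA}
With at most finitely many exceptions, a finite simple exceptional group of Lie type is a Hurwitz group if and only if it is none of
$${}^2B_2(q),\quad {}^3D_4(3^f),\quad E_6(7^f),\quad {}^2E_6(7^f),\qquad F_4(2^f),\ {}^2F_4(2^f)\ \text{ with }3\nmid f.$$
\end{theoA}

For the classical groups, Theorems \ref{BCD} and \ref{typeA} give the following.

\begin{theoB}
Let $q$ be prime to $42$ and sufficiently large in terms of $n$.
\begin{itemize}
\item[(i)] $\PSp_n(q)$, $n\geq6$, is Hurwitz if and only if $n\notin\{10,12,18\}$ or $q\equiv\pm1\pmod 7$.
\item[(ii)] $\mathrm{P}\Omega^\epsilon_n(q)$, $n\geq7$, is not Hurwitz for $n=7,10$. If $n\in\{9,11,16,17,18,24\}$ or $(n,\epsilon)=(12,-)$, it is Hurwitz if and only if $q\equiv\pm1\pmod 7$. In all other cases it is Hurwitz.
\item[(iii)] $\PSL_n(q)$ and $\PSU_n(q^2)$ are Hurwitz if $n\geq20$ and $n\notin\{23,24,25,31\}$.
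\end{itemize}
\end{theoB}

The idea of deforming a representation of $\Delta$ until it becomes Zariski dense comes from \cite{LLM1,LLM2}, where it is carried out in characteristic $0$, building on Weil \cite{We}. Here we deform in characteristic $p$, and we start from triples whose conjugacy classes are stable under the given Frobenius map. This controls the field of definition, and so reaches every large $q$ and also the twisted groups. Our lower bounds on $q$ are not explicit. We do not treat the classical groups in characteristics $2$, $3$, $7$, nor the linear and unitary groups omitted from (iii).

\smallskip

In what follows $q$ is a power of the prime $p$, $\F$ is an algebraic closure of $\F_p$, and $K\supset\F$ is an algebraically closed field of infinite transcendence degree. The letter $G$ denotes a connected semisimple algebraic group over $\F$, with Lie algebra $\g$. The letter $\sigma$ denotes the Frobenius map of an $\F_q$-structure on $G$, split or not. We write $d_g(V)$ for the dimension of the fixed space of $g$ on $V$. For a $\Delta$-module $V$ we set
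$$e(V)=\dim V-d_x(V)-d_y(V)-d_z(V).$$
Thus $e(V)\geq e(V')+e(V/V')$ for every submodule $V'$. Scott's inequality \cite{Sc} states that $e(V)\geq-\dim V^\Delta-\dim (V^*)^\Delta$.

\section{Families of Hurwitz triples}

Let $\Gamma=\langle x,y,z\mid x^2=y^3=z^7=xyz\rangle$ and $h=xyz$, so that $h$ is central and $\Delta=\Gamma/\langle h\rangle$. The group $\Gamma$ is perfect and has a balanced presentation. Hence homomorphisms from $\Gamma$ lift uniquely through central extensions. Every non-trivial finite quotient of $\Gamma$ has order divisible by $7$, so $\Gamma$ has no proper subgroup of index less than $7$.

A \emph{triple} in $G$ is a homomorphism $\Gamma\to G(K)$ sending $h$ to the centre. We write it as $t=(x,y,z)$. It is \emph{dense} if its image is Zariski dense, and \emph{irreducible} if its image lies in no proper parabolic subgroup. Consider the product map
$$\mu:x^G\times y^G\times z^G\to G,$$
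and put
$$\delta_G(t)=\dim x^G+\dim y^G+\dim z^G-2\dim G.$$
This number is even. An irreducible component $X$ of $\mu^{-1}(h)$ is called a \emph{family}. It consists of triples and has dimension at least $\dim G+\delta_G(t)$. There are finitely many families, and each is defined over $\F$ and stable under conjugation. We write $t_X$ for a generic point of $X$ and $H_X$ for the Zariski closure of the group that it generates. We call $X$ \emph{dense} if $H_X=G$. A central isogeny induces a finite bijective map on triples, and so a bijection on families.

We call $t$ \emph{smooth} if $d\mu$ is surjective at $t$. In that case $t$ lies in a unique family $X$, and $\dim X=\dim G+\delta_G(t)$. Uniqueness has the following consequence.
\begin{itemize}
\item[($*$)] Let $Y\subseteq\mu^{-1}(h)$ be an irreducible subvariety whose set of $G$-conjugates is $\sigma$-stable. If some triple of $Y$ lies in a unique family $X$, then $Y\subseteq X$ and $X$ is $\sigma$-stable.
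\end{itemize}

\begin{lemma}\label{smooth}
Let $t$ be a triple in $G$.
\begin{itemize}
\item[(i)] If the $\Gamma$-module $\g$ has no non-zero trivial quotient, then $t$ is smooth. This holds if $G$ is simply connected and $t$ is dense, or generates $G^\sigma$ with $q$ large.
\item[(ii)] An irreducible triple in $\SL_n$ is smooth.
\item[(iii)] Suppose that $t$ lies in a connected semisimple subgroup $M$ with Lie algebra $\m$. Then $\delta_G(t)\geq\delta_M(t)+e(\g/\m)$. If $t$ is smooth in $M$ and $\g/\m$ has no non-zero trivial quotient, then $t$ is smooth in $G$.
\end{itemize}
\end{lemma}

\begin{proof}
After translation, the tangent space of $g^G$ at $g$ contains $(1-g)\g$. So the image of $d\mu$ contains $(1-x)\g+(1-y)\g=[\g,\Gamma]$. If $G$ is simply connected, then $\g$ is spanned by the root vectors and their brackets, so $[\g,G]=\g$. The same holds for $G^\sigma$ when $q$ is large. This proves (i).

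The classes of $\SL_n$ are $\mathrm{GL}_n$-classes. So in (ii) the image of $d\mu$ contains $[\mathfrak{gl}_n,\Gamma]$, which is $\mathfrak{sl}_n$ by Schur's lemma.

In (iii), the tangent space of $g^G$ contains that of $g^M$, which lies in $\m$. Its image in $\g/\m$ contains $(1-g)(\g/\m)$. Both assertions follow.
\end{proof}

Let $\tau(t)$ be the transcendence degree over $\F$ of the field generated by the eigenvalues of all elements of $\langle t\rangle$, in a rational representation with finite kernel. It does not depend on the representation, nor on the algebraic group in which $t$ is considered. In a direct or central product, it is at most the sum of its values on the factors.

We recall some facts on the quotient $\pi:G^3\to G^3/\!\!/G$, see \cite{Mar,BMR}. For every reductive subgroup $H$, connected or not, the map $H^3/\!\!/H\to G^3/\!\!/G$ is finite. The fibre of $\pi$ through an irreducible triple is a single orbit, of dimension $\dim G$. An irreducible closed subgroup of $G(K)$ is reductive, and is conjugate to a subgroup defined over $\F$. Applying the first fact to $G\leq\SL_n$, we see that $\tau(t)$ is the transcendence degree of the point $\pi(t)$.

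\begin{lemma}\label{tau}
\begin{itemize}
\item[(i)] If $t_X$ is irreducible, then $\tau(t_X)=\dim X-\dim G\geq\delta_G(t_X)$.
\item[(ii)] If $t$ is dense, then $0<\tau(t)\leq\delta_G(t)$.
\item[(iii)] A representation of $\Gamma$ of dimension $n$ has $\tau=0$ if $n\leq5$, $\tau\leq2$ if $n\leq11$, and $\tau\leq4$ if $n=12$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the description of the fibres of $\pi$. For the same reason $\tau(t)\leq\delta_G(t)$ for every smooth irreducible triple, and this applies to a dense triple lifted to the simply connected cover. An irreducible triple with $\tau=0$ is conjugate into $G(\F)$, so it generates a finite group. This proves (ii).

For an irreducible triple in $\SL_n$ we get $\tau\leq\delta\leq n^2+2-c_2-c_3-c_7$, where $c_m$ is the least sum of squares of $m$ integers with sum $n$. This bound is $0$ for $n\leq5$, $2$ for $6\leq n\leq11$, and $4$ for $n=12$. Summing over composition factors gives (iii).
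\end{proof}

\begin{lemma}\label{special}
Suppose that the family $X$ contains an irreducible triple $t$. Then $t_X$ is irreducible, and $t$ is conjugate to a triple $t'$ in $H_X$ such that $H_X=H_X^\circ\langle t'\rangle$.
\end{lemma}

\begin{proof}
The reducible triples form a closed set, because flag varieties are complete. So $H=H_X$ is irreducible, and we may assume that it is defined over $\F$. Let $Y\subseteq H^3$ be the smallest closed $H^\circ$-stable set that is defined over $\F$ and contains $t_X$. It is irreducible, so all its points have the same image in $(H/H^\circ)^3$. By finiteness, $\pi(Y)$ is closed, and so it contains $\pi(X)$. Hence $\pi(t)=\pi(t')$ for some $t'\in Y(K)$, and $t'$ is conjugate to $t$.
\end{proof}

We now pass to finite fields. Bounds and implied constants depend only on the rank of $G$. A set has \emph{bounded complexity} if it is defined by boundedly many equations and inequations of bounded degree.

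A Steinberg endomorphism $\Phi$ of a simple group $G$ has a level $q_\Phi$, a power of $\sqrt p$, and $|G^\Phi|\asymp q_\Phi^{\dim G}$. Up to conjugation, there are boundedly many $\Phi$ of each level. Since $\Phi$ is given by polynomials of degree $O(q_\Phi)$ and has finitely many fixed points, B\'ezout's theorem gives
\begin{equation}\label{bez}
|Z^\Phi|=O(q_\Phi^{\dim Z})
\end{equation}
for every set $Z$ of bounded complexity in $G$ or $G^3$.

\begin{proposition}\label{finite}
Let $G$ be simple and adjoint, and let $q$ be sufficiently large in terms of the rank. If $G$ has a $\sigma$-stable dense family $X$, then the simple group $(G^\sigma)'$ is Hurwitz.
\end{proposition}

\begin{proof}
We use the theorem of Larsen and Pink \cite[Theorem 0.5]{LP}: a finite subgroup of $G$ either lies in a proper closed subgroup of bounded complexity, or lies between $(G^\Phi)'$ and $G^\Phi$ for some Steinberg endomorphism $\Phi$.

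Write $d=\dim X=\dim G+\delta$, where $\delta\geq2$. The variety $X$ is geometrically irreducible of bounded complexity, so $|X^\sigma|=q^d(1+O(q^{-1/2}))$ by \cite{LW}. Consider the triples of $X$ that have infinite centralizer or lie in one of the above proper subgroups. They form a set of bounded complexity that does not contain $t_X$. So we may discard them, losing $O(q^{d-1})$ points.

Each remaining $t\in X^\sigma$ generates a perfect group, which must be some $(G^\Phi)'$. Its centralizer has bounded order. By \eqref{bez}, the triples with a given level $q_\Phi$ therefore lie in $O(q_\Phi^{\delta})$ orbits of $G$. Each orbit contains $O(q^{\dim G})$ points of $X^\sigma$. Summing a geometric series, we find $O(c^\delta q^d)$ triples with $q_\Phi\leq cq$. Taking $c$ small, we obtain a triple with $q_\Phi>cq$. It generates a subgroup of bounded index in the large simple group $(G^\sigma)'$, and hence the whole group.
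\end{proof}

Our constructions start from the next two families. For $p$ odd, let $A$ be the $7$-dimensional module of $G_2$. Let $U$ be the $6$-dimensional module of $\Sp_6$ if $p$ is odd, and of $G_2$ if $p=2$.

\begin{lemma}\label{basic}
The group $G_2$, and for $p$ odd the group $\Sp_6$, has a dense family that is stable under every $\sigma$. Its triples act as follows.
\begin{itemize}
\item[(i)] $d_x(A)=3$. The module $A$ is free over $\langle z\rangle$, and over $\langle y\rangle$ it is the sum of a free module and a trivial line. Hence, for every $\Delta$-module $W$,
\begin{equation}\label{AW}
e(A\otimes W)=d_x(W)-d_y(W).
\end{equation}
\item[(ii)] On $U$ we have $h=-1$, and $x$ has two eigenspaces of dimension $3$ (three Jordan blocks of size $2$ if $p=2$). The module $U$ is free over $\langle -y\rangle$. For $p\neq7$, the eigenvalues of $-z$ are the six primitive $7$th roots of unity.
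\end{itemize}
Part {\rm(ii)} holds for every irreducible self-dual $6$-dimensional module with $\tau>0$.
\end{lemma}

\begin{proof}
By \cite{Ma1,TV}, the groups $G_2(p^\ell)$ and $\PSp_6(p^\ell)$ are Hurwitz for all large primes $\ell$. A generating triple is smooth, so it lies in a unique family, which is stable under the $p^\ell$-Frobenius. When $\ell$ exceeds the number of families, this family is stable under the $p$-Frobenius. Some family $X$ occurs for infinitely many $\ell$. By Lemma \ref{special}, $H_X$ contains conjugates of infinitely many groups $G(\F_{p^\ell})$. So $H_X=G$ by \eqref{bez}.

As $\tau(t_X)>0$, the proof of Lemma \ref{tau}(iii) shows that $x,y,z$ lie in classes of $\SL_7$ or $\SL_6$ of the largest possible dimension. Together with self-duality and $\det x=1$, this gives the stated forms. Finally, for $w=\dim W$, the fixed spaces of $x,y,z$ on $A\otimes W$ have dimensions $4w-d_x(W)$, $2w+d_y(W)$ and $w$.
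\end{proof}

\section{The groups $F_4(q)$, $E_6(q)$ and ${}^2E_6(q)$}

In this section and the next, $G$ is simply connected. We take the maximal closed subgroups of positive dimension, and their composition factors on $\g$ and on the minimal module, from \cite{LS1} (completed for $E_8$ in characteristic $3$ in \cite{CST}). We take the dimensions of unipotent classes from \cite[Chapter 22]{LS2}.

Fix an epimorphism $\Gamma\to L=\PSL_2(7)$, and suppose for the moment that $p\neq7$. Let $R$ be a $3$-dimensional irreducible $L$-module. On $R$, the element $x$ has eigenvalues $1,-1,-1$ (it is a transvection if $p=2$), the group $\langle y\rangle$ acts freely, and $z$ has eigenvalues $\theta,\theta^2,\theta^4$ with $\theta$ of order $7$. The composition factors of $R\otimes R^*$ have dimensions $1,8$, or $1,7,1$ if $p=3$. For $p$ odd, $R\otimes R=R^*\oplus B$, where $B=S^2R$ is irreducible and orthogonal of dimension $6$.

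View $F_4$ as the centralizer of a graph automorphism of $E_6$. Consider the subsystem subgroups $M_1=A_2\tilde A_2<F_4$ and $M_2=A_2^3<E_6$, with $M_1<M_2$. They are quotients of $\SL_3^2$ and $\SL_3^3$ by a central subgroup scheme $\boldsymbol\mu_3$. For suitable natural modules $V_1,V_2$ of the two factors of $M_1$, we have $\g=\m_i\oplus W_i\oplus W_i^*$ with
$$W_1=V_1\otimes S^2V_2^*\quad(G=F_4),\qquad W_2=V_1\otimes V_2^*\otimes V_2^*\quad(G=E_6).$$
Let $t_0$ be the triple in $M_1$ given by $V_1=V_2=R$. The $27$-dimensional module $V_{27}$ of $E_6$ then restricts to $L$ as
\begin{equation}\label{27}
(R\otimes R)\oplus(R^*\otimes R^*)\oplus(R\otimes R^*).
\end{equation}
The $26$-dimensional Weyl module $V_{26}$ of $F_4$ has the same composition factors, less one trivial factor.

\begin{proposition}\label{t0}
Let $p\neq7$. The triple $t_0$ is smooth in $E_6$, and $\delta_{E_6}(t_0)\geq4$. If $p$ is odd, it is smooth in $F_4$, and $\delta_{F_4}(t_0)\geq2$. In both groups its conjugacy class is stable under every $\sigma$.
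\end{proposition}

\begin{proof}
By Lemma \ref{smooth}(ii), $t_0$ is smooth in $\SL_3^2$ and in $\SL_3^3$, with $\delta=0$. If $p\neq3$, the isogeny onto $M_i$ is \'etale, so $t_0$ is smooth in $M_i$.

Let $p=3$. The class of $y$ in $\SL_3$ is the regular unipotent class. It is an open subscheme of $\{\operatorname{tr}g=\operatorname{tr}g^{-1}=0\}$, so it is stable under multiplication by $\boldsymbol\mu_3$. The product map of the cover is thus $\boldsymbol\mu_3$-equivariant, where $\boldsymbol\mu_3$ acts on the class of $y$. Passing to quotients, we get a map to $M_i$ that is smooth at $t_0$ and factors through the product map of $M_i$. So again $t_0$ is smooth in $M_i$.

The modules $W_1=R\otimes B$ (for $p$ odd) and $W_2=R\otimes R^*\otimes R^*$, and their duals, have no trivial submodule or quotient. Indeed, $B$ and $R\otimes R^*$ have no composition factor of dimension $3$. For $p$ odd,
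$$e(W_1)=18-8-6-3=1,\qquad e(W_2)=27-13-9-3=2.$$
Lemma \ref{smooth}(iii) now gives smoothness, and gives the bounds on $\delta$ for $p$ odd. For $p=2$, the classes of $y$ and $z$ in $E_6$ have dimensions $18+2\cdot18=54$ and $18+2\cdot24=66$. The element $x$ has type $3A_1$, so its class has dimension $40$. Thus $\delta=4$.

Finally, we may assume that $\sigma$ induces a split Frobenius map on $F_4$ and $M_1$. It sends $R$ to $R$ or to $R^*$. The element $-1$ of the Weyl group of $F_4$ normalizes $M_1$ and dualizes both $V_1$ and $V_2$. Hence $\sigma(t_0)$ is conjugate to $t_0$.
\end{proof}

\begin{lemma}\label{irr}
Let $s\in G$ be a semisimple element whose centralizer $M$ is a semisimple group. If $t$ is an irreducible triple of $M$ with no non-zero fixed vector on $\g/\m$, then $t$ is irreducible in $G$.
\end{lemma}

\begin{proof}
By \cite[Corollary 3.21]{BMR}, a subgroup of $M$ is $G$-completely reducible if and only if it is $M$-completely reducible. So it suffices to show that $C=C_G(t)^\circ$ is trivial. The element $s$ normalizes $C$ and acts trivially on its Lie algebra, which lies in $\m$. Hence $C\leq M$, and so $C=1$.
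\end{proof}

We next examine the maximal subgroups.

\begin{lemma}\label{max}
Let $t$ be an irreducible triple in $F_4$ or $E_6$. Then $\tau(t)\leq4$. Moreover $\tau(t)\leq2$, unless $t$ is dense in $G$ or in a maximal subgroup $F_4$ of $E_6$.
\end{lemma}

\begin{proof}
By \cite{La}, the classes of elements of orders $2,3,7$ have dimensions at most $28,36,44$ in $F_4$, and at most $40,54,66$ in adjoint $E_6$. So dense triples have $\tau\leq4$.

If $t$ is not dense and $\tau(t)>0$, then $t$ lies in a reductive maximal subgroup of positive dimension. Its component group has order prime to $7$, so $t$ lies in its identity component. This is one of
\begin{align*}
F_4:&\quad B_4,\ C_4,\ D_4,\ A_1C_3,\ A_2\tilde A_2,\ A_1G_2,\ G_2,\ A_1;\\
E_6:&\quad F_4,\ C_4,\ A_1A_5,\ A_2^3,\ D_4T_2,\ T_6,\ A_2G_2,\ G_2,\ A_2.
\end{align*}
Apart from $F_4$, each of these gives $\tau\leq2$ by Lemma \ref{tau}(iii). For $F_4<E_6$, apply the result for $F_4$.
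\end{proof}

\begin{lemma}\label{B4C3}
Let $p\neq2,7$. No subgroup $L$ of $B_4$ or $C_3$ has the same composition factors on $V_{26}$ as $\langle t_0\rangle$. In particular, $t_0$ is irreducible in $F_4$.
\end{lemma}

\begin{proof}
By \eqref{27} these factors are $B,B,R,R^*$, together with one of dimension $8$, or with two of dimensions $7$ and $1$ if $p=3$. Under $B_4$ the factors of $V_{26}$ have dimensions $1,9,16$. This forces $p=3$, and the factors of the $9$-dimensional module must be $B$ and one of $R,R^*$. This contradicts self-duality. Under $C_3$ the natural module occurs twice, so it must be $B$. But $B$ is not symplectic.

The group $L$ has no non-trivial homomorphism to $\PGL_2$. So if $t_0$ lay in a parabolic subgroup, its image in a Levi subgroup would lie in $B_3$, $C_3$, $A_2$ or $\tilde A_2$. Each of these is contained in $B_4$ or $C_3$.
\end{proof}

\begin{theorem}\label{F4}
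For $q$ sufficiently large, $F_4(q)$ is Hurwitz if and only if $q$ is odd or a power of $8$.
\end{theorem}

\begin{proof}
The condition is necessary by \cite{Pi}. By Proposition \ref{finite}, it remains to find a $\sigma$-stable dense family.

Suppose that $p\neq2,7$, and let $X$ be the family of $t_0$. It is $\sigma$-stable by ($*$). By Lemmas \ref{B4C3}, \ref{special} and \ref{tau}, we have $\tau(t_X)\geq2$, and $H_X$ contains a conjugate of $t_0$. If $H_X\neq G$, then $H_X$ lies in $B_4$, $A_1C_3$, $A_1G_2$, $A_2\tilde A_2$ or $A_1$. (Here $D_4<B_4$, and the maximal subgroups $C_4$ and $G_2$ occur only for $p=2$ and $p=7$.) The last two give $\tau=0$. In the first three, a conjugate of $t_0$ lies in $B_4$, in $C_3$ or in $G_2<B_4$, contrary to Lemma \ref{B4C3}.

Suppose that $p=7$. In $M=A_1G_2$, let $t$ have as components a generating triple of $L<\PGL_2(7)$ and the generic triple of Lemma \ref{basic}. The closure of $\langle t\rangle$ is $L\times G_2$. We have $\g/\m=A\otimes S$, where $S$ is the $5$-dimensional irreducible module of $\PGL_2$. So $\g$ has no trivial composition factor, and $t$ is smooth and irreducible. By \eqref{AW}, $\delta_G(t)\geq2+(3-1)=4$. The family of $t$ is $\sigma$-stable by ($*$), and dense by Lemma \ref{max}.

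Suppose that $p=2$. By \cite{Pi}, $F_4(8)$ is generated by a triple in which $x$ has type $A_1+\tilde A_1$, and $y,z$ have centralizers of dimensions $16,8$. This triple is smooth and irreducible, with $\delta=28+36+44-104=4$. Its family is defined over $\F_8$ by ($*$), and is dense by Lemma \ref{max}.
\end{proof}

\begin{theorem}\label{E6}
For $q$ sufficiently large, each of $E_6(q)$ and ${}^2E_6(q)$ is Hurwitz if and only if $p\neq7$.
\end{theorem}

\begin{proof}
Let $p\neq7$, and let $X$ be the family of $t_0$ in $E_6$. It is stable under every $\sigma$. It also contains an irreducible triple. For $p=2$, the triple $t_0$ is irreducible by Lemma \ref{irr}, since $M_2$ is the centralizer of an element of order $3$. For $p$ odd, $X$ contains the dense family of $F_4$ through $t_0$. Hence $\tau(t_X)\geq4$.

If $X$ is not dense, then $t_X$ is dense in a subgroup $F_4$, by Lemma \ref{max}. Now $d_z(\g)=12$, and $d_z(V_{27})=3$ by \eqref{27}. So the centralizer of $z$ in this $F_4$ has dimension $12-2=10$. This gives $\tau(t_X)\leq28+36+42-104=2$, a contradiction. Thus Proposition \ref{finite} applies.

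Let $p=7$. By \cite{Pi}, ${}^2E_6(q)$ is not Hurwitz, and in a generating triple of $E_6(q)$ the centralizers of $x,y,z$ have dimensions $38,28,12$. Such a triple is smooth and irreducible with $\delta=0$, so its orbit is open in its family. There are finitely many such orbits, and hence finitely many such $q$.
\end{proof}

\section{The groups $E_7(q)$ and $E_8(q)$}

We define a triple $t$ in a subgroup $M$ of $G$ by giving its two components. In the table, the name of an algebraic group stands for the generic triple of its dense family constructed above. The two components are chosen independently.
$$\begin{array}{c|c|c|c|c}
G&p&M&\text{components of }t&\g/\m\text{ has the composition factors of}\\\hline
E_7&\text{odd}&G_2C_3&G_2,\ \Sp_6&A\otimes(\Lambda^2U/K)\\
E_8&\text{odd}&G_2F_4&G_2,\ F_4&A\otimes V_{26}\\
E_7&2&A_2A_5&R,\ G_2<\SL(U)&R\otimes\Lambda^2U\text{ and its dual}\\
E_8&2&A_2E_6&R,\ E_6&R\otimes V_{27}\text{ and its dual}
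\end{array}$$
The closure of $\langle t\rangle$ is $M$ in the first two rows. In the last two it is $L\times G_2$ and $L\times E_6$.

\begin{proposition}\label{t78}
The triple $t$ is smooth and irreducible in $G$, and its family is $\sigma$-stable. Moreover, $\delta_G(t)>4$ for $G=E_7$, and $\delta_G(t)>6$ for $G=E_8$.
\end{proposition}

\begin{proof}
In each case the simply connected cover of $M$ is \'etale over $M$, and $\g/\m$ has no trivial composition factor. So $t$ is smooth by Lemma \ref{smooth}. For $p$ odd it is irreducible because $M$ is maximal. For $p=2$ we apply Lemma \ref{irr}, with $s$ of order $3$. The subgroup $M$ may be taken $\sigma$-stable with split factors, and for $p=2$ the module $R$ is defined over $\F_2$. So ($*$) applies.

Let $p$ be odd, and let $N$ be the non-trivial composition factor of $\Lambda^2U$ or of $V_{26}$. Since $e(A)=0$, Lemma \ref{smooth}(iii) and \eqref{AW} give
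$$\delta_G(t)\geq4+d_x(N)-d_y(N).$$
For $E_7$, we have $d_x(\Lambda^2U)=9$ and $d_y(\Lambda^2U)=5$. The module $N$ is a submodule of codimension $1$, taken modulo a line if $p=3$. Hence $d_x(N)\geq7$ and $d_y(N)\leq6$.

For $E_8$ with $p\neq7$, formula \eqref{27} gives $d_x(V_{27})=15$ and $d_y(V_{27})=9$. In the same way $d_x(N)\geq13$ and $d_y(N)\leq10$. For $p=7$, the module $V_{26}$ restricts to $A_1G_2$ as $(A\otimes\mathfrak{sl}_2)\oplus S$, so $d_x(N)=14$ and $d_y(N)=8$.

Let $p=2$. In both groups $x$ is conjugate to a product of root elements for four pairwise orthogonal simple roots. In Bourbaki's numbering these are $\alpha_1,\alpha_2,\alpha_5,\alpha_7$ in $E_7$, and $\alpha_1,\alpha_2,\alpha_6,\alpha_8$ in $E_8$. So $x$ has type $4A_1$, and its class has dimension $70$ or $128$ respectively. The group $\langle y\rangle$ acts freely on $\g/\m$. Each non-trivial eigenvalue of $z$ has multiplicity $2$ on $\Lambda^2U$ and $4$ on $V_{27}$. Hence $d_z(R\otimes\Lambda^2U)=6$ and $d_z(R\otimes V_{27})=12$. Therefore
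\begin{align*}
\delta_{E_7}(t)&=70+(30+60)+(36+78)-266=8,\\
\delta_{E_8}(t)&=128+(60+108)+(72+138)-496=10.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{E78}
The simple groups $E_7(q)$ and $E_8(q)$ are Hurwitz for all sufficiently large $q$.
\end{theorem}

\begin{proof}
Let $X$ be the family of $t$. By Lemma \ref{special}, $H_X$ is irreducible, and we may assume that it contains $t$. Also $\tau(t_X)\geq\delta_G(t)$. Suppose that $H_X\neq G$.

Let $G=E_7$. Since $H_X$ contains $G_2$, it normalizes neither a maximal torus nor $A_1^7$. The other reductive maximal subgroups of positive dimension have soluble component groups. Those which can contain $G_2$ have identity component among
$$A_1D_6,\ A_7,\ A_2A_5,\ A_1^3D_4,\ D_4,\ E_6T_1,\ A_1F_4,\ G_2C_3,\ A_1G_2.$$
Lemmas \ref{tau}(iii) and \ref{max} give $\tau(t_X)\leq4$, a contradiction.

Let $G=E_8$. If $p$ is odd, then $H_X=G_2F_4$ by maximality. So $\tau(t_X)\leq2+4$, a contradiction. If $p=2$, then $H_X$ contains $L\times E_6$, so it lies in a subgroup $A_1E_7$ or $A_2E_6$. In the first case $L\times E_6$ projects trivially to $A_1$. It then lies in the Levi factor $E_7$, although it is irreducible. In the second case $\tau(t_X)\leq4$, again a contradiction.

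Thus $X$ is dense, and Proposition \ref{finite} applies.
\end{proof}

\section{The classical groups}

From now on $p\nmid42$. In particular $e$ is additive, and by \cite{We} we have $e(V)=\dim H^1(\Delta,V)$ whenever $V$ and $V^*$ have no non-zero fixed vectors. For $\Gamma$-modules $V,W$ on which $h$ acts as the same scalar, put $e(V,W)=e(V^*\otimes W)$.

We build orthogonal modules with $h=1$ and symplectic modules with $h=-1$. Besides $R$, $B$, $A$ and $U$, we use the following irreducible modules:
\begin{itemize}
\item the $7$-dimensional module $E$ of $\PSL_2(8)$ with rational character;
\item faithful modules $P$ and $D$ of $\SL_2(7)$, of dimensions $4$ and $8$;
\item the modules $S_j=S^{j-1}S_2$ for $2\leq j\leq5$, where $S_2$ is one of the three irreducible $2$-dimensional $\Gamma$-modules.
\end{itemize}
We write $S_5'$ for the module obtained from another choice of $S_2$. The table gives the multiplicities of the eigenvalues of $x$ and of $hy$, starting with $1$ (with $\sqrt{-1}$ for $x$ when $h=-1$). It also gives the exponents $k$ of the eigenvalues $\theta^k$ of $hz$.
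$$\begin{array}{c|c|c|l||c|c|c|l}
h=1&x&y&z&h=-1&x&-y&-z\\\hline
R&1,2&1,1,1&1,2,4&P&2,2&2,1,1&0,1,2,4\\
B&4,2&2,2,2&\pm1,\pm2,\pm3&U&3,3&2,2,2&\pm1,\pm2,\pm3\\
A&3,4&3,2,2&0,\pm1,\pm2,\pm3&D&4,4&2,3,3&0,0,\pm1,\pm2,\pm3\\
E&3,4&1,3,3&0,\pm1,\pm2,\pm3&S_2&1,1&0,1,1&\pm1\\
S_3&1,2&1,1,1&0,\pm2&S_4&2,2&2,1,1&\pm1,\pm3\\
S_5&3,2&1,2,2&0,\pm2,\pm3&&&&
\end{array}$$
Apart from $R$ and $P$, the modules on the left are orthogonal and those on the right are symplectic. The modules $B$, $E$, $D$, $R\oplus R^*$ and $P\oplus P^*$ are stable under the $q$-Frobenius, up to isomorphism. So are the $S_j$ if $q\equiv\pm1\pmod7$. The number $e(V,W)$ is $\dim V\dim W$ minus the three scalar products of the multiplicity vectors. All values of $e$ below are read from the table in this way.

For an orthogonal or symplectic module $V$, let $G=\SO(V)$ or $\Sp(V)$. Then $\g=\g(V)$ is $\Lambda^2V$ or $S^2V$, and $\delta_G=e(\g)$.

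\begin{proposition}\label{glue}
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $V=V_1\perp\dots\perp V_m$, where the $V_i$ are irreducible and pairwise non-isomorphic, and the graph joining $i\neq j$ when $e(V_i,V_j)>0$ is connected.
\item[(b)] $V=(Z\oplus Z^*)\perp W$, where $Z\in\{R,P\}$, $W$ is irreducible and $e(Z,W)>0$.
\end{itemize}
Then the corresponding triple $t$ lies in a unique family $X$ of $G$, and $H_X$ is irreducible on the natural module.
\end{proposition}

\begin{proof}
Since $p\nmid42$, the scheme $\mu^{-1}(h)$ has tangent space $Z^1(\Delta,\g)$ at $t$. We first show that its completed local ring $\mathcal O$ at $t$ is a domain, which gives uniqueness. In case (a), $t$ is smooth.

In case (b), the connected centralizer of $t$ is a one-dimensional torus, with weight spaces $\g_{-2},\dots,\g_2$. The cokernel of $d\mu$ has dimension $1$. So $\mu^{-1}(h)$ is locally defined by one equation $f$ in a smooth variety with tangent space $Z^1(\Delta,\g)$. The quadratic part of $f$ vanishes at a cocycle $u$ exactly when $u$ extends to second order. This happens exactly when the cup product $[u,u]\in H^2(\Delta,\g)\cong K$ is zero (see \cite{Go}). Up to a non-zero scalar,
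$$[u,u]=\langle u_1,u_{-1}\rangle+2\langle u_2,u_{-2}\rangle,$$
where $\langle\,,\rangle$ is the Poincar\'e duality pairing between $H^1(\Delta,\g_i)$ and $H^1(\Delta,\g_{-i})$. Now $e(\g_1)=e(Z,W)>0$. Also $\g_2$ is $\Lambda^2R$ or $S^2P$, so $e(\g_2)=1$. Hence this quadratic form has rank at least $4$ and is irreducible. The quadratic part of $f$ has the same zeros, so it is a non-zero multiple of this form. Thus the graded ring of $\mathcal O$ is a domain, and so is $\mathcal O$.

Suppose that $t_X$ has an invariant subspace of dimension $l$, with $0<l<\dim V$. The scheme of pairs (triple, invariant $l$-space) is then proper and surjective over $\operatorname{Spec}\mathcal O$. The module $V$ is semisimple and multiplicity-free. So it has finitely many submodules $V'$, and each satisfies $\Hom_\Gamma(V',V/V')=0$. The closed fibre is therefore finite and reduced, and the scheme of pairs is a finite disjoint union of closed subschemes of $\operatorname{Spec}\mathcal O$. As $\mathcal O$ is a domain, one of these is the whole of $\operatorname{Spec}\mathcal O$.

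The corresponding $V'$ deforms along every tangent vector. That is, the map
$$H^1(\Delta,\g)\to H^1(\Delta,\Hom(V',V/V'))$$
is zero. But by hypothesis there are constituents $Z_1$ of $V'$ and $Z_2$ of $V/V'$, not dual to each other, with $e(Z_1,Z_2)>0$. The module $\Hom(Z_1,Z_2)$ is a direct summand of $\g$ with non-zero $H^1$, and on it the above map is injective. This is a contradiction.
\end{proof}

We apply this first to the following modules.
$$\begin{array}{ll|ll}
\multicolumn{2}{c|}{\text{orthogonal}}&\multicolumn{2}{c}{\text{symplectic}}\\\hline
{[8]}:&K\perp E&\langle8\rangle:&D\\
{[9]}:&B\perp S_3&\langle10\rangle:&(P\oplus P^*)\perp S_2\\
{[11]}:&(R\oplus R^*)\perp S_5&\langle12\rangle:&D\perp S_4\\
{[12]}:&(R\oplus R^*)\perp B&\langle16\rangle:&(P\oplus P^*)\perp D
\end{array}$$
In each sum, $e=2$ for the two orthogonal summands. For an irreducible summand $W$ we have $e(\g(W))\geq0$ by Scott's inequality. Moreover $e(\g(D))=2$ and $e(\g(Z\oplus Z^*))=1+1-2=0$. So $\delta\geq2$ in all cases, and $\delta=4$ for $\langle16\rangle$. We use the labels $[n]$ and $\langle n\rangle$ for the resulting families and for their members.

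\begin{lemma}\label{small}
These eight families are dense.
\end{lemma}

\begin{proof}
Put $H=H_X$ and $n=\dim V$. We have $\tau(t_X)\geq2$, and $\tau(t_X)\geq4$ if $n=16$.

Suppose that $V$ is not homogeneous for $H^\circ$. The form matches the homogeneous components with their duals. So $\Gamma$ permutes transitively at least $7$ non-degenerate subspaces, each of dimension at least $2$, whose direct sum is $V$. Hence $n=16$, and $V$ is induced from a $2$-dimensional module of a subgroup of index $8$. By the Riemann--Hurwitz formula, this subgroup is a triangle group of type $(3,3,7)$ modulo $\langle h\rangle$. Its $2$-dimensional representations with $h=-1$ have only finitely many characters. This gives $\tau=0$, a contradiction.

So $V$ is homogeneous, and $H^\circ$ is semisimple with at most four simple factors. The group $\Gamma$ normalizes each factor and induces inner automorphisms on it. The projection of $t_X$ to some factor $J$ is then dense. By Lemma \ref{tau}, $J$ is not of type $A_1,\dots,A_4$ or $B_2$. Write $V=V'\otimes V''$, where $V'$ is an irreducible $J$-module. Then $\dim V'\geq6$.

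If $V'\neq V$, then $\dim V''=2$ and $n\in\{12,16\}$. For $n=16$ this gives $\tau\leq2$. For $n=12$, the module $V'$ is symplectic and is as in Lemma \ref{basic}(ii). Then $V$ is orthogonal with $d_z(V)=2$, whereas $d_z([12])=0$.

Hence $V'=V$. By \cite{Lu}, either $J=G$, or $V$ is a spin module of $B_3$ (with $n=8$) or of $B_4$ or $D_5$ (with $n=16$). The last two give $\tau\leq2$. A dense triple in $B_3$ would lie in a dense family, by Lemma \ref{special}. Some $\Omega_7(q)$ would then be Hurwitz by Proposition \ref{finite}, which is false. Thus $H=G$.
\end{proof}

\begin{lemma}\label{large}
In case {\rm(a)} of Proposition \ref{glue}, let $m\geq2$. Suppose that $V_1$ is the generic member of a dense family of $J$, where $J=G_2$ with $V_1=A$, or $J=\Sp(V_1)$. Suppose that $V_2,\dots,V_m$ are non-trivial and defined over $\F$. Then $X$ is dense.
\end{lemma}

\begin{proof}
The closure of $\langle t\rangle$ is $H_0=J\times N$, where $N$ is the finite group induced on $V_1^\perp$. The triple $t$ is irreducible in $G$. By Lemma \ref{special}, we may assume that $H=H_X$ satisfies $H=H^\circ H_0$. In the decomposition
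$$\g=\g(V_1)\oplus\g(V_1^\perp)\oplus\bigoplus_{j\geq2}V_1\otimes V_j,$$
no two summands have a common $H_0$-composition factor, and each $V_1\otimes V_j$ is irreducible. So the Lie algebra $\h$ of $H$ is the sum of its intersections with the summands.

Let $W$ be the sum of $V_1$ and of those $V_j$ for which $V_1\otimes V_j\subseteq\h$. Taking brackets shows that $\h\cap\g(V_1^\perp)$ preserves $W$. So $W$ is an irreducible $\h$-submodule. It is the only composition factor of $V$ on which the Lie algebra of $J$ acts non-trivially. Hence it is a homogeneous component of the socle, and it is fixed by $H^\circ$. It is also fixed by $H_0$, so $W=V$ by Proposition \ref{glue}. Thus $\h$ contains $V_1\otimes V_1^\perp$, which generates $\g$.
\end{proof}

For the negative results, suppose that $h=\pm1$ on an $n$-dimensional module $V$. Suppose also that the traces $s,u,r$ of $x,hy,hz$, lifted to characteristic $0$, are integers. Then $u\equiv n\pmod3$ and $r\equiv n\pmod 7$. Further, $s\equiv n\pmod4$ if $h=1$, and $s=0$ if $h=-1$. Averaging characters over the three cyclic groups gives
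\begin{equation}\label{sq}
\begin{aligned}
e(S^2V)&=\frac{n(n+1)}{84}-\frac{s^2+hn}4-\frac{u(u+1)}3-\frac{3r(r+1)}7,\\
e(\Lambda^2V)&=\frac{n(n-1)}{84}-\frac{s^2-hn}4-\frac{u(u-1)}3-\frac{3r(r-1)}7.
\end{aligned}
\end{equation}
The use of these two modules as obstructions is due to \cite{DTZ,VZ}. We repeat the short calculation that we need.

\begin{theorem}\label{BCD}
Parts {\rm(i)} and {\rm(ii)} of Theorem B hold.
\end{theorem}

\begin{proof}
\emph{Existence.} Each dense family above has infinitely many non-isomorphic irreducible members over $\F$. So Lemma \ref{large} applies to sums in which a family is repeated.

By \eqref{AW}, $e(A,W)=2$ for $W=B,E,S_5,S_5',[8],[9],[11],[12]$. Add one or more copies of $A$ to
$$B,\quad E,\quad[8],\quad[12],\quad[8]\perp[8],\quad B\perp[12],\quad[8]\perp[8]\perp[8].$$
Together with $[8]$ and $[12]$, this gives dense families of $\SO_n$ for all $n\geq8$ other than $9,10,11,16,17,18,24$. If $q\equiv\pm1\pmod7$, we also use $[9]$ and $[11]$, and we add copies of $A$ to $S_5$, $[9]$, $S_5\perp S_5'$ and $[11]$. This gives $n=9,11,12,16,17,18,24$.

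In the symplectic case $e(U,W)=d_{-z}(W)$ and $e(\langle8\rangle,\langle16\rangle)=2$. Add zero or more copies of $U$ to $\langle8\rangle$, $\langle16\rangle$ and $\langle8\rangle\perp\langle16\rangle$. Together with $U$, this gives all even $n\geq6$ other than $10,12,18$. If $q\equiv\pm1\pmod7$, we also use $\langle10\rangle$, $\langle12\rangle$ and $U\perp\langle12\rangle$.

We check $\sigma$-stability by means of ($*$). A semisimple module determines its triple up to conjugacy in the full isometry group. This settles the symplectic case. It also settles every orthogonal sum having an odd-dimensional orthogonal summand, for both types of form, since the triple is then centralized by an isometry of determinant $-1$.

Only $[12]$ is left. Its starting module gives at most two classes of triples in $\SO_{12}$, interchanged by a reflection. So $[12]$ is stable under the Frobenius map of at least one type $\epsilon$. Then $\SO_{12}^\epsilon(q)$ contains a conjugate of $z$, which has each primitive $7$th root of unity as a double eigenvalue. Such an element decomposes the space into hyperbolic pieces and two-dimensional hermitian spaces, so $\epsilon=+$. Now apply Proposition \ref{finite}.

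\emph{Non-existence.} The case $n=7$ was recalled in the Introduction. Lift a generating triple of the simple group to the natural module $V$, so that $h=\pm1$. Scott's inequality gives $e(\g)\geq0$, and $e\geq-2$ for the other one of $S^2V$ and $\Lambda^2V$.

Let $V$ be orthogonal of dimension $10$. If $h=1$, then $e(S^2V)\leq55-31-19-9=-4$. If $h=-1$, then $e(\Lambda^2V)\leq45-25-15-7=-2$. Both are impossible.

In the remaining cases $q\not\equiv\pm1\pmod7$. The spectrum of $hz$ is stable under inversion and $q$th powers, so \eqref{sq} applies. Let $V$ be orthogonal, with $n\in\{9,11,16,17,18,24\}$ or $(n,\epsilon)=(12,-)$. In the last case $r\neq-2$, as we have just seen. Then \eqref{sq} gives $e(S^2V)\leq-4$ if $h=1$, and $e(\Lambda^2V)<0$ if $h=-1$. Finally, let $V$ be symplectic with $n\in\{10,12,18\}$. Then \eqref{sq} gives $e(\Lambda^2V)\leq-4$ if $h=-1$, and $e(S^2V)<0$ if $h=1$. Each case contradicts Scott's inequality.
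\end{proof}

\begin{theorem}\label{typeA}
Let $n\geq20$ and $n\notin\{23,24,25,31\}$. Then $\PSL_n(q)$ and $\PSU_n(q^2)$ are Hurwitz for all sufficiently large $q$ prime to $42$.
\end{theorem}

\begin{proof}
Let $V=V_1\perp\dots\perp V_m$ be orthogonal, as in Lemma \ref{large}. By Scott's inequality,
$$e(S^2V)\geq-2m+\sum_{i<j}e(V_i,V_j),$$
and each term of the sum is non-negative. So $e(S^2V)\geq0$ as soon as $m$ of these terms equal $2$. This holds for $A\perp B\perp E$, $A\perp B\perp[8]$ and $A\perp E\perp[12]$, of dimensions $20,21,26$. It also holds when we add at least two copies of $A$ to one of
$$B\perp E,\quad B\perp[8],\quad E\perp[8],\quad[8]\perp[8],\quad B\perp[12],\quad E\perp[12],\quad[8]\perp[8]\perp[8].$$
These give all $n\geq27$ except $31$. For $n=22$ we take the symplectic module $U\perp\langle16\rangle$. Here $e(U,\langle16\rangle)=4$, so $e(\Lambda^2V)\geq0$.

In each case we obtain a dense family of $M=\SO_n$ or $\Sp_n$, stable under all Frobenius maps of $M$. View its generic triple $t$ in $G=\SL_n$. It is smooth by Lemma \ref{smooth}(ii). Since $e(K)=-2$, we have $e(\g/\m)\geq2$, and so $\delta_G(t)>\delta_M(t)$.

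Let $X$ be the family of $t$ in $G$. The perfect group $H_X$ contains a conjugate of the maximal connected subgroup $M$. So it is $G$ or a conjugate of $M$. The dimensions of the semisimple classes of $M$ are determined by their eigenvalues. Hence the second possibility gives $\tau(t_X)\leq\delta_M(t)$, contrary to Lemma \ref{tau}(i).

Thus $X$ is dense. We may choose $M$ stable under $\sigma$ in both the linear and the unitary case. Then $X$ is $\sigma$-stable by ($*$), and Proposition \ref{finite} applies.
\end{proof}

\begin{remark}
{\rm None of the values $n=19,23,24,25,31$ can be added to Theorem \ref{typeA}. Take $q\equiv2\pmod3$ and $q\equiv3\pmod7$, with $\gcd(n,q-1)\leq2$. Then \eqref{sq} applies to every triple in $\SL_n(q)$. It gives $e(S^2V)<0$ or $e(\Lambda^2V)<0$, so $\PSL_n(q)$ is not Hurwitz (compare \cite{DTZ,VZ}).}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BMR} M. Bate, B. Martin and G. R\"ohrle, A geometric approach to complete reducibility, \emph{Invent. Math.} 161 (2005), 177--218.

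\bibitem{Co} M. Conder, An update on Hurwitz groups, \emph{Groups Complex. Cryptol.} 2 (2010), 35--49.

\bibitem{CST} D. A. Craven, D. I. Stewart and A. R. Thomas, A new maximal subgroup of $E_8$ in characteristic $3$, \emph{Proc. Amer. Math. Soc.} 150 (2022), 1435--1448.

\bibitem{DTZ} L. Di Martino, M. C. Tamburini and A. E. Zalesskii, On Hurwitz groups of low rank, \emph{Comm. Algebra} 28 (2000), 5383--5404.

\bibitem{Go} W. M. Goldman, The symplectic nature of fundamental groups of surfaces, \emph{Adv. Math.} 54 (1984), 200--225.

\bibitem{Jo} G. A. Jones, Ree groups and Riemann surfaces, \emph{J. Algebra} 165 (1994), 41--62.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{LLM1} M. Larsen, A. Lubotzky and C. Marion, Deformation theory and finite simple quotients of triangle groups I, \emph{J. Eur. Math. Soc.} 16 (2014), 1349--1375.

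\bibitem{LLM2} M. Larsen, A. Lubotzky and C. Marion, Deformation theory and finite simple quotients of triangle groups II, \emph{Groups Geom. Dyn.} 8 (2014), 811--836.

\bibitem{LP} M. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011), 1105--1158.

\bibitem{La} R. Lawther, Elements of specified order in simple algebraic groups, \emph{Trans. Amer. Math. Soc.} 357 (2005), 221--245.

\bibitem{LS1} M. W. Liebeck and G. M. Seitz, The maximal subgroups of positive dimension in exceptional algebraic groups, \emph{Mem. Amer. Math. Soc.} 169 (2004), no. 802.

\bibitem{LS2} M. W. Liebeck and G. M. Seitz, \emph{Unipotent and nilpotent classes in simple algebraic groups and Lie algebras}, Math. Surveys Monogr. 180, Amer. Math. Soc., 2012.

\bibitem{LSh} M. W. Liebeck and A. Shalev, Classical groups, probabilistic methods, and the $(2,3)$-generation problem, \emph{Ann. of Math.} 144 (1996), 77--125.

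\bibitem{Lu} F. L\"ubeck, Small degree representations of finite Chevalley groups in defining characteristic, \emph{LMS J. Comput. Math.} 4 (2001), 135--169.

\bibitem{LM} F. L\"ubeck and G. Malle, $(2,3)$-generation of exceptional groups, \emph{J. London Math. Soc.} 59 (1999), 109--122.

\bibitem{LT} A. Lucchini and M. C. Tamburini, Classical groups of large rank as Hurwitz groups, \emph{J. Algebra} 219 (1999), 531--546.

\bibitem{LTW} A. Lucchini, M. C. Tamburini and J. S. Wilson, Hurwitz groups of large rank, \emph{J. London Math. Soc.} 61 (2000), 81--92.

\bibitem{Ma1} G. Malle, Hurwitz groups and $G_2(q)$, \emph{Canad. Math. Bull.} 33 (1990), 349--357.

\bibitem{Ma2} G. Malle, Small rank exceptional Hurwitz groups, in \emph{Groups of Lie type and their geometries (Como, 1993)}, Cambridge Univ. Press, 1995, 173--183.

\bibitem{Mar} B. Martin, Reductive subgroups of reductive groups in nonzero characteristic, \emph{J. Algebra} 262 (2003), 265--286.

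\bibitem{Pe} M. A. Pellegrini, The $(2,3)$-generation of the classical simple groups of dimension $6$ and $7$, arXiv:1503.07056.

\bibitem{PT} M. A. Pellegrini and M. C. Tamburini Bellani, Scott's formula and Hurwitz groups, \emph{J. Algebra} 443 (2015), 126--141.

\bibitem{Pi} E. Pierro, Hurwitz generation in groups of types $F_4$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$, \emph{J. Group Theory} 25 (2022); arXiv:2003.12595.

\bibitem{Sc} L. L. Scott, Matrices and cohomology, \emph{Ann. of Math.} 105 (1977), 473--492.

\bibitem{TV} M. C. Tamburini Bellani and M. Vsemirnov, Hurwitz generation of $\PSp_6(q)$, \emph{Comm. Algebra} 43 (2015), 4159--4169.

\bibitem{VZ} R. Vincent and A. E. Zalesski, Non-Hurwitz classical groups, \emph{LMS J. Comput. Math.} 10 (2007), 21--82.

\bibitem{We} A. Weil, Remarks on the cohomology of groups, \emph{Ann. of Math.} 80 (1964), 149--157.

\end{thebibliography}

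\end{document}
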